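# Graded Trees and Approximate Minimum $s$–$t$ Cuts in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we give a randomized $O(m/\epsilon^2)$-time algorithm that finds a $(1+\epsilon)$-approximate minimum $s$–$t$ cut, and hence approximates the maximum flow value, in any connected undirected capacitated graph with $n$ vertices and $m$ edges. For fixed $\epsilon$ this is optimal, and it improves upon the previous best runtime of $O(m\log^5 n\log\log n)$ (Vaughn 2026). To obtain this result we use the ball growing with retraction of Jambulapati and Sidford to build, in linear time, a tree that represents a fixed cut with a loss that is constant on average over the tree edges. We combine it with a randomized barrier method whose cost depends only on this average.

## 1 Introduction

Over the past three decades, approximating minimum $s$–$t$ cuts in undirected graphs has driven the development of fast graph algorithms. It motivated cut sparsification [BK96], the use of electrical flows [CKMST11], and congestion approximators and fast oblivious routing [She13, KLOS14]. This work led to a nearly linear time algorithm [Pen16] with an overhead of roughly $\log^{41}n$, and to a continuing effort to reduce that overhead [She17, LRW25, FLL25, Vau26].

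The current fastest algorithm for constant $\epsilon$ [Vau26] computes a flow and runs in time
$$O(m\log^5 n\log\log n/\sqrt\epsilon+m\log^3 n\log\log n/\epsilon).$$
Whether the cut problem has a linear time approximation scheme has remained open. To our knowledge, not even a constant factor approximation was known in linear time. Each of the three standard tools loses a logarithm: tree embeddings have congestion $\Theta(\log n)$ in the worst case [Räc08], sampled sparsifiers have $\Theta(n\log n)$ edges, and multiplicative weights needs $\Theta(\log n)$ rounds to satisfy $n$ constraints.

Jambulapati and Sidford [JS20] faced an analogue of the first obstacle for Laplacian systems. They showed that the logarithm in ball growing disappears if a small part of the graph may be set aside and treated by more expensive means. The main conceptual contribution of this paper is that, for cuts, this principle removes all three logarithms when applied at every scale. We never ask for a guarantee on every piece of the graph. We ask only that pieces which lose a large factor are rare, and we design a solver that spends extra time only on those pieces.

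**Paper Organization.** The rest of this section gives notation (Section 1.1), our results (Section 1.2), our approach (Section 1.3), and previous work (Section 1.4). In Section 2 we construct low-congestion forests, and in Section 3 we assemble them into a tree. Section 4 gives the solver and proves the main theorems. Two implementation lemmas are proved in Appendix A.

### 1.1 Preliminaries

**Graphs**: The input $G=(V,E,u)$ is a connected undirected graph with $n\ge2$ vertices, $m$ edges and capacities $u_e>0$. Parallel edges are allowed, and self-loops are discarded. We let $\partial U$ be the set of edges with exactly one endpoint in $U$, and $\mathrm{cap}_G(U)$ be their total capacity. For a graph $H$ on a subset of $V$, we write $\mathrm{cap}_H(U)$ for $\mathrm{cap}_H(U\cap V(H))$. Positive numbers are *polynomially bounded* if the ratio of the largest to the smallest is $m^{O(1)}$.

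**Demands**: A demand is a nonzero $b\in\mathbb R^V$ with $b(V)=0$, where $b(U):=\sum_{v\in U}b_v$. The *ratio* of a set $U$ with $b(U)>0$ is $\mathrm{cap}_G(U)/b(U)$. We let $\mathrm{OPT}$ be the minimum ratio.

**Rooted Forests**: We let $p(v)$ be the parent of $v$, and $S_v$ be the set of descendants of $v$, including $v$. The *height* $h_v\ge1$ is the number of vertices on a longest downward path from $v$. A set $U$ *splits* a non-root $v$ if it contains exactly one of $v$ and $p(v)$.

**Loads**: Let $F$ be a rooted spanning forest of a graph $H$. We set $\mathrm{load}_F(e):=\mathrm{cap}_H(S_v)$ if $e$ is the parent edge of $v$, and $\mathrm{load}_F(e):=0$ if $e\notin F$. We let $P_e$ be the forest path between the endpoints of $e$ if they lie in one tree, and the union of their paths to their roots otherwise. The parent edge of $v$ lies in $P_e$ exactly when $e\in\partial S_v$. Hence for any edge lengths $\ell$,
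$$\sum_e u_e\,\ell(P_e)=\sum_e\ell_e\,\mathrm{load}_F(e).\tag{1}$$

**Runtimes**: Scalar operations (arithmetic, comparison, rounding, powers, logarithms, and drawing a uniform number from $[0,1]$) have unit cost. We use four standard primitives:

- maximum spanning forests in expected linear time [KKT95];
- medians in linear time [BFPRT73];
- lowest common ancestors in $O(1)$ time after linear preprocessing [HT84];
- sampling from a fixed finite distribution in $O(1)$ time after linear preprocessing [Vos91].

Lowest common ancestors and subtree sums give all the values $\mathrm{cap}(S_v)$ of a rooted forest in linear time.

### 1.2 Our Results

Our main result is the following.

**Theorem 1.1 (Linear Time Minimum $s$–$t$ Cut).** *There is a randomized algorithm which, given $G$ with arbitrary positive capacities, vertices $s\neq t$, and $\epsilon\in(0,1]$, outputs an $s$–$t$ cut in $O(m/\epsilon^2)$ time. With probability at least $2/3$, its capacity is at most $1+\epsilon$ times the minimum.*

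The best of $k$ runs fails with probability at most $3^{-k}$. The algorithm returns a cut and its value, but not a flow. For $\epsilon$ below an inverse polylogarithm, methods with a $1/\epsilon$ dependence remain faster. We derive Theorem 1.1 from a statement for general demands, where $1/\mathrm{OPT}$ is the minimum congestion needed to route $b$.

**Theorem 1.2 (General Demands).** *Given $G$ with polynomially bounded capacities, a demand $b$, and $\epsilon\in(0,1]$, a set of ratio at most $(1+\epsilon)\mathrm{OPT}$ can be found in $O(m/\epsilon^2)$ time with probability at least $2/3$.*

To prove this we introduce the following preconditioner.

**Definition 1.3 (Graded Tree).** A *graded tree* for $G$ is a rooted tree $T$ on $V$, not necessarily a subgraph of $G$, with *grades* $a_v\ge1$. Its *size* is
$$\Psi:=m+2\sum_{v\in V}h_v^4a_v^6.$$
It *captures* a set $U\subseteq V$ if
$$\sum_{v\text{ split by }U}\frac{\mathrm{cap}_G(S_v)}{a_v}\le\mathrm{cap}_G(U).$$

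For context, a tree drawn from Räcke's distribution satisfies such an inequality in expectation when every grade is $\Theta(\log n)$. We show that the grades can instead be constant on average.

**Theorem 1.4 (Graded Trees of Linear Size).** *For $G$ with polynomially bounded capacities, Algorithm 2 runs in expected $O(m)$ time and returns a graded tree with $\mathbb E\Psi=O(m)$. Each fixed set $U$ is captured with probability at least $0.95$.*

**Theorem 1.5 (Cuts from Graded Trees).** *There is an algorithm which, given $G$, a demand $b$, $\epsilon\in(0,1]$, and a graded tree of size $\Psi$, runs in $O(\Psi/\epsilon^2)$ time. If the tree captures some set of ratio $\mathrm{OPT}$, then with probability at least $0.97$ the algorithm returns a set of ratio at most $(1+\epsilon)\mathrm{OPT}$.*

### 1.3 Overview of Approach

#### 1.3.1 Forests with Few Roots

A ball that grows for a long time grows exponentially, so most of it is close to a small inner ball [JS20]. We turn the vertices of the inner ball into roots. In a graph with $M$ edges this gives a forest with $O(M/L)$ roots whose average stretch depends only on $L$. A short run of multiplicative weights converts stretch into congestion, and the few edges on which it fails create further roots.

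#### 1.3.2 Graded Trees

We contract the forest, sample edges, and repeat. At the level with $m/k$ vertices the accumulated loss is a small power of $k$, which the grades at that level can absorb. Since we do not oversample by $\log n$, some cuts lose most of their capacity, and later levels may choose exactly those cuts. We show that any family of disjoint sets contains few of them, so we can afford to raise their grades.

#### 1.3.3 The Solver

To certify that a captured set is nearly feasible, it suffices to meet the demand of each $S_v$ to relative accuracy $\epsilon/a_v$. We give each such constraint a slack, which we update using one random edge of $\partial S_v$ at a time. A constraint is updated more often as its slack shrinks, so the slack stays positive. A single barrier potential bounds the total update cost. If that potential becomes large, then the iterates reveal a violated cut.

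### 1.4 Previous Work

**Cuts and Flows:** Preconditioning a first-order method by a family of cuts is due to Sherman [She13]. The nearly linear time algorithms cited above construct families that work for all demands. Ours needs to work for just one unknown cut. For the *global* minimum cut, which has no prescribed terminals, essentially linear time was recently obtained by spanning tree methods [GH26].

**Graph Decomposition:** Lemmas 2.1 and 2.2 adapt Section 2 of [JS20], which builds on [AKPW95]. That paper suggests that its ultrasparsifiers might speed up flow algorithms, but it gives no cut or flow algorithm. The passage from stretch to congestion is due to Räcke [Räc08]. Mądry [Mąd10] introduced the recursion that removes overloaded tree edges, sparsifies the contracted graph, and preserves a fixed cut with good probability. Lemma 2.3 is a form of his rerouting argument. His recursion loses polylogarithmic factors at each level. Our grades are similar in spirit to scaling distortion [ABN07].

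**Sparsifiers:** Keeping a bundle of sparse subgraphs and sampling the other edges follows [NI92, Kou14]. Counting projections of cuts onto a class of edges follows [FHHP11].

**Sampling Methods for Games:** Sampling-based solvers go back to [GK95] and were applied to flows in [ST18]. Their bounds contain logarithmic factors. Our potential is a scalar relative of the barriers used for linear-size sparsification in [BSS12] and its randomized version [LS15].

## 2 Low-Congestion Forests with Few Roots

In this section we construct one level of the graded tree. We give a decomposition in Section 2.1, use it to bound stretch in Section 2.2, and pass to congestion in Section 2.3.

### 2.1 Graph Decomposition

We need the following variant of the retraction lemma of [JS20].

**Lemma 2.1.** *Let $K$ be a graph with a distinguished vertex $\bot$ and edge weights $\omega_e\ge1$ of total at most $\Omega$. Let $\beta\in(0,1]$ and let $r\ge1$ be an integer. In linear time we can find a rooted spanning forest of $K$ of depth at most $r$, and mark some of its trees, so that:*

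- *$\bot$ is the root of a marked tree, and at most $4\cdot2^{-\beta r}\Omega$ other trees are marked;*
- *the edges joining two different trees that are not both marked have total weight at most $\beta\Omega$.*

*Proof.* We repeatedly grow a breadth-first ball in the remaining graph, starting the first one at $\bot$. Let $B_i$ be the ball of radius $i$, and let $\Omega_i$ be the weight of the remaining edges with an endpoint in $B_i$. Stop at the first $R\ge1$ with $\Omega_R\le(1+\beta)\Omega_{R-1}$, and delete $B_R$ and its incident edges.

The edges leaving $B_R$ have weight at most $\Omega_R-\Omega_{R-1}\le\beta\Omega_R$. The values $\Omega_R$ of all the balls sum to at most $\Omega$. So the edges between balls have weight at most $\beta\Omega$.

If $R\le r$, keep the breadth-first tree, and mark it only if its root is $\bot$. If $R>r$, make every vertex of $B_{R-r}$ a root, let the other vertices keep their parents, and mark all these trees. In this case $B_{R-r}$ is connected and $\Omega_{R-r}\ge1$, so the stopping rule gives
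$$|B_{R-r}|\le2\Omega_{R-r}\le2(1+\beta)^{1-r}\Omega_R\le4\cdot2^{-\beta r}\Omega_R.$$
Summing over the balls proves the first claim. The second holds because each ball is either one tree or entirely marked. Every scanned edge is deleted, so the time is linear. ∎

### 2.2 Obtaining Low-Stretch Forests

**Lemma 2.2.** *Let $H$ be a connected graph with at least one edge, polynomially bounded lengths $\ell_e$, and weights $w_e\ge1$ of total $W$. For $L\ge2$, in $O(L|E(H)|+\log m)$ time we can find a rooted spanning forest with at most $1+12W/L$ roots and*
$$\sum_e w_e\frac{\ell(P_e)}{\ell_e}\le\alpha_0W,\qquad\text{where }1\le\alpha_0=\alpha_0(L)=O(L^{1/60}).$$

*Proof.* Set
$$\sigma=150,\quad\gamma=L^{1/\sigma},\quad\beta=1/(2\gamma),\quad r=\lceil2\gamma\log_2L\rceil,\quad\rho=4r.$$
Scale the minimum length to $1$, and put $e$ in class $j$ if $\rho^{j-1}\le\ell_e<\rho^j$.

We grow a forest on $V(H)\cup\{\bot\}$, starting with no edges, and call its components *clusters*. Each cluster has a center, and the cluster containing $\bot$ always has center $\bot$. To *ground* a cluster is to join its center to $\bot$ by an edge of length zero, unless it already contains $\bot$.

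> **Algorithm 1: LowStretchForest.** For $j=1,2,\dots$, until every edge has been deactivated:
> 1. Activate class $j$. An active edge of class $j-t$ has *age* $t$ and weight $\omega_e=w_e\gamma^t$.
> 2. Contract the clusters and apply Lemma 2.1 to the active edges between different clusters. Add the edges of the resulting trees to the forest. Each merged cluster inherits the center of its root. Ground the marked ones.
> 3. Deactivate every active edge that now lies within a cluster.
> 4. For every remaining active edge of age $\sigma-1$, ground the clusters of its endpoints and deactivate it.
> 5. Ground every cluster with at least $L$ vertices.
>
> Now $V(H)$ lies in one cluster. Ground it, declare the neighbors of $\bot$ to be roots, and delete $\bot$.

*(Root Bound)*: Let $\Omega^{(j)}$ be the total $\omega$-weight of the active edges after Step 1 of round $j$. The edges surviving Step 3 have weight at most $\beta\Omega^{(j)}$, so they contribute at most $\Omega^{(j)}/2$ to $\Omega^{(j+1)}$. Hence $\sum_j\Omega^{(j)}\le2W$.

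Since $2^{-\beta r}\le1/L$, Step 2 creates at most $8W/L$ roots in total. An edge handled in Step 4 has $\omega_e\ge L/\gamma$. So there are at most $W/L$ such edges, and they create at most $2W/L$ roots. Step 5 creates at most $|V(H)|/L\le2W/L$ roots, and the last line creates at most one.

*(Stretch Bound)*: At the start of round $j$, every vertex is within forest distance $\rho^j$ of its center. This follows by induction: Step 2 increases the bound to at most $\rho^j+r(\rho^j+2\rho^j)\le\rho^{j+1}$, and grounding preserves it. An edge deactivated in round $j$ at age $t$ therefore has $\ell(P_e)\le2\rho^{j+1}\le2\rho^{t+2}\ell_e$. Since $w_e\rho^t=\omega_e(\rho/\gamma)^t$,
$$\sum_ew_e\frac{\ell(P_e)}{\ell_e}\le2\rho^2(\rho/\gamma)^\sigma\sum_j\Omega^{(j)}\le4\gamma^2(12\log_2L)^{\sigma+2}\,W.$$
We let $\alpha_0$ be the coefficient of $W$, which is $O(L^{1/60})$ because $\gamma^2=L^{1/75}$.

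*(Runtime)*: There are $O(\log m)$ rounds, and each edge is active in at most $\sigma$ of them. We store a cluster label at each vertex, and a round touches only clusters incident to active edges. The cluster of $\bot$ keeps its label. Every other cluster starts the round with fewer than $L$ vertices, so relabeling costs $O(L)$ per active edge. ∎

### 2.3 Obtaining Low-Congestion Forests

Simply deleting a forest edge can greatly increase other loads. The next lemma, following [Mąd10], avoids this.

**Lemma 2.3.** *Given a rooted spanning forest $F$ of $H$ and a set $X$ of its edges, in linear time we can find a rooted spanning forest $F'\subseteq F\setminus X$ with at most $4|X|$ additional roots and $\mathrm{load}_{F'}\le2\,\mathrm{load}_F$.*

*Proof.* Let $K$ be the union of the paths from the endpoints of $X$ to their roots. Let $Z$ consist of the old roots, the endpoints of $X$, and the vertices of degree at least $3$ in $K$. There are at most $2|X|$ vertices of the last kind. The set $Z$ divides $K$ into paths, and each edge of $X$ is one of them. Delete an edge of least load from each path. Every component now contains exactly one vertex of $Z$, which becomes its root.

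An edge outside $K$ has the same set of vertices below it as before. Let $e$ be a surviving edge on a path from which $e'$ was deleted. The new set below $e$ is the difference of the two nested sets that were below $e$ and $e'$. Its capacity is at most $\mathrm{load}_F(e)+\mathrm{load}_F(e')\le2\,\mathrm{load}_F(e)$. ∎

**Theorem 2.4.** *Let $H$ be connected, with at least one edge, at most $M\le2m$ vertices, at most $M$ edges, and polynomially bounded capacities. Let $L$ be an integer with $2\le L\le M$. In $O(L^2M+L\log m)$ time we can sample a rooted spanning forest $F$ with $O(M/L)$ roots and depth at most $2L$ such that every edge satisfies*
$$\mathbb E\,\mathrm{load}_F(e)\le\alpha(L)\,u_e,\qquad\text{where }1\le\alpha(L)=O(L^{1/50}).$$

*Proof.* Start with $w_e=1$. For $t=1,\dots,L$, let $F_t$ be the forest of Lemma 2.2 for weights $w$ and lengths $\ell_e=w_e/u_e$, and set
$$z_t(e):=\frac{\mathrm{load}_{F_t}(e)}{\alpha_0Lu_e},\qquad w_e\gets w_e\,(1+\min\{z_t(e),1\}).$$
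By (1), the weights before the update satisfy $\sum_ew_ez_t(e)\le\sum_ew_e/L$. So the total weight never exceeds $(1+1/L)^LM\le3M$, and the lengths stay polynomially bounded.

Choose $t$ uniformly at random. Let $X$ consist of the following edges of $F_t$:

- the at most $3M/L$ edges with $z_t(e)>1$;
- the at most $3M/L$ edges whose final weight exceeds $L$;
- the at most $M/L$ parent edges of vertices whose depth lies in the least common residue class modulo $L$.

Let $F$ be the result of Lemma 2.3. It has $O(M/L)$ roots. Paths in $F_t\setminus X$ have fewer than $2L$ edges, which bounds the depth.

An edge with final weight above $L$ is never in $F$. For any other edge, the inequality $1+z\ge2^z$ on $[0,1]$ gives $\sum_t\min\{z_t(e),1\}\le\log_2L$. Therefore
$$\mathbb E\,\mathrm{load}_F(e)\le\frac1L\sum_{t:\,z_t(e)\le1}2\alpha_0Lu_e\,z_t(e)\le(2\alpha_0\log_2L)\,u_e.\qquad∎$$

## 3 Efficient Construction of Graded Trees

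In this section we prove Theorem 1.4. Contracting the forest of Theorem 2.4 reduces the number of vertices. In Section 3.1 we show how to reduce the number of edges, and in Section 3.2 we alternate the two steps.

### 3.1 Sparsification for Most Sets of Every Partition

**Lemma 3.1.** *Let $H$ be connected with $N$ vertices and at most $M$ edges, and let $q\ge1$ be an integer. In expected $O(qM)$ time we can find a connected reweighted spanning subgraph $\tilde H$ with at most $qN+2M/q$ edges, each of capacity $u_e$ or $qu_e$, with the following properties.*

1. *For every fixed $U$, $\mathbb E\,\mathrm{cap}_{\tilde H}(U)\le2\,\mathrm{cap}_H(U)$.*
2. *Let $\mathrm{bad}(\theta)$ be the largest number of pairwise disjoint sets $S$ with $\mathrm{cap}_H(S)>\theta\,\mathrm{cap}_{\tilde H}(S)$. For every $\theta\ge33$,*
$$\mathbb E\,\mathrm{bad}(\theta)\le100\,qM\exp(-\theta/128).$$

*Proof.* For $j=1,\dots,q$, let $B_j$ be a maximum spanning forest of $H\setminus(B_1\cup\dots\cup B_{j-1})$, and keep all these edges. Put each other edge into a set $X$ independently with probability $1/q$, and keep the edges of $X$ with capacity $qu_e$. Redraw $X$ until $|X|\le2M/q$.

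Redrawing conditions on an event of probability at least $1/2$, so it at most doubles the expectation of a nonnegative variable. This proves Property 1. For Property 2 it suffices to prove half the stated bound for a single draw.

*(Reduction to One Capacity Class)*: For $c\in\mathbb Z$, let $E_c$ be the edges outside the forests with $2^c\le u_e<2^{c+1}$. Let $B_j^c$ be the edges of $B_j$ of capacity at least $2^c$. The endpoints of each edge of $E_c$ are connected in every $B_j^c$. Define
$$n_c(S):=|\partial S\cap E_c|,\qquad s_c(S):=|\partial S\cap E_c\cap X|+\frac1q\sum_{j=1}^q|\partial S\cap B_j^c|.$$
Then $n_c(S)>0$ implies $s_c(S)\ge1$. Summing a geometric series for each forest edge gives the first of the following inequalities, and the second is immediate:
$$\sum_c2^cq\,s_c(S)\le2\,\mathrm{cap}_{\tilde H}(S),\qquad\mathrm{cap}_H(S)\le\mathrm{cap}_{\tilde H}(S)+\sum_c2^{c+1}n_c(S).$$
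Let $\tau=(\theta-1)/4\ge8$, and call $S$ *$c$-bad* if $n_c(S)>\tau q\,s_c(S)$. By these inequalities, every set counted by $\mathrm{bad}(\theta)$ is $c$-bad for some $c$. So $\mathrm{bad}(\theta)\le\sum_cN_c$, where $N_c$ is the largest number of disjoint $c$-bad sets.

*(Reduction to One Cut)*: Suppose $S_1,\dots,S_t$ are disjoint and $c$-bad, with $t\ge1$. Let $z=\sum_is_c(S_i)\ge t$. An edge lies in at most two of the sets $\partial S_i$. If it lies in at least one, then the union of a uniformly random subfamily cuts it with probability $1/2$. Hence some union $U$ has $n_c(U)\ge\tau qz/4$ and $s_c(U)\le z$. With $s=\lfloor z\rfloor\ge t$, the following event therefore holds:
$$\mathcal E_s:\quad\exists\,U,j\ \text{ with }\ |\partial U\cap B_j^c|\le s,\quad|\partial U\cap E_c|\ge\tau qs/4,\quad|\partial U\cap E_c\cap X|\le s.$$
This event is possible only if $s\le|E_c|$.

*(Counting)*: Fix $j$ and take the union of the paths in $B_j^c$ between the endpoints of edges of $E_c$. Divide this forest at those endpoints and at its vertices of degree at least $3$. This gives at most $4|E_c|$ segments, and each of the paths is a union of segments.

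An edge of $E_c$ lies in $\partial U$ exactly when its path has an odd number of edges in $\partial U$. So $\partial U\cap E_c$ is determined by the segments that have an odd number of edges in $\partial U$, and there are at most $s$ of these. Thus $\partial U\cap E_c$ belongs to a family of at most $(12|E_c|/s)^s$ sets, and this family does not depend on $X$.

A set of at least $\tau qs/4$ edges has at least $\tau s/4\ge2s$ sampled edges in expectation. By the Chernoff bound, it has at most $s$ with probability at most $\exp(-\tau s/32)$. A union bound now gives
$$\Pr[\mathcal E_s]\le(\zeta/s)^s,\qquad\zeta:=12q|E_c|\exp(-\tau/32).$$
Consequently $\mathbb EN_c\le2\zeta+\sum_{s>2\zeta}s(\zeta/s)^s\le4\zeta$. Summing over $c$ gives at most $50\,qM\exp(-\theta/128)$. ∎

### 3.2 Putting it All Together

Let $g$ be a sufficiently large integer constant, and set
$$g_i=2^ig,\qquad q_i=g_i^2,\qquad L_i=g_i^4,\qquad k_i=\prod_{j<i}g_j,\qquad M_i=\frac{2m}{k_i},\qquad A_i=L_i\prod_{j\le i}4\alpha(L_j).$$
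Since $\alpha(L_j)^6=O(g_j^{0.48})$, we have
$$2^{i(i-1)/2}\le k_i\le2^{O(i^2)},\qquad L_i=2^{O(i+1)},\qquad A_i^6\le2^{O(i+1)}k_i^{0.48}.\tag{2}$$

> **Algorithm 2: GradedTree.** Set $H_0=G$, $V_0=V$ and $i=0$.
> 1. While $M_i\ge L_i$ and $|V_i|>1$:
>    - Sample a forest $F_i$ of $H_i$ by Theorem 2.4 with parameters $M_i,L_i$. Let $V_{i+1}$ be its set of roots.
>    - Form $H_i'$ on $V_{i+1}$ by contracting each tree into its root.
>    - Obtain $H_{i+1}$ from $H_i'$ by Lemma 3.1 with parameters $M_i,q_i$. Increment $i$.
> 2. Set $I=i$. Let $F_I$ be a maximum spanning tree of $H_I$, rooted arbitrarily.
> 3. A non-root vertex $v$ of $F_i$ has *level* $i$. Let its parent in $T$ be its parent in $F_i$.
> 4. Give the root of $T$ grade $1$. For $v$ of level $i$, with $S_v$ taken in $T$, set
> $$R_v=\frac{\mathrm{cap}_G(S_v)}{\mathrm{cap}_{H_i}(S_v)},\qquad a_v=40\cdot2^iA_i\max\{1,R_v\}.$$

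For $v$ of level $i$, the set $S_v\cap V_i$ consists of the descendants of $v$ in $F_i$. So the denominator of $R_v$ is the load of the parent edge of $v$ in $F_i$. It is positive because $H_i$ is connected.

*Proof of Theorem 1.4.*

*(Runtime)*: We claim that $H_i$ has at most $M_i$ vertices and at most $M_i$ edges. This holds for $i=0$. Inductively, $H_{i+1}$ has $O(M_i/L_i)$ vertices and $O(q_iM_i/L_i+M_i/q_i)=O(M_i/g_i^2)$ edges. Both are at most $M_{i+1}$ when $g$ is large.

Capacities grow by a factor of at most $k_i^2\le4m^2$, so they stay polynomially bounded. By (2), $I=O(\sqrt{\log m})$. The expected time is therefore $O(m+\sum_{i\le I}(L_i^2M_i+L_i\log m))=O(m)$.

*(Capture)*: Fix $U$. For $i\le I$ let $C_i=\mathrm{cap}_{H_i}(U)$, and let $D_i$ be the total load of the edges of $F_i$ cut by $U$. Set both to zero for $i>I$.

When the loop runs at level $i$, Theorem 2.4 gives $\mathbb E[D_i\mid H_i]\le\alpha(L_i)C_i$. If $U$ cuts the image of $e$ in $H_i'$, then it cuts $e$ or an edge of $P_e$. Applying (1) to the indicator of $\partial U$ gives $\mathrm{cap}_{H_i'}(U)\le C_i+D_i$. By Lemma 3.1, $\mathbb EC_{i+1}\le4\alpha(L_i)\,\mathbb EC_i$.

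At the last level, either $F_I$ has no edges or $H_I$ has fewer than $L_I$ edges. Each edge of $F_I$ is a heaviest edge of its fundamental cut, so $D_I\le L_IC_I$. Hence $\mathbb ED_i\le A_i\,\mathrm{cap}_G(U)$ for all $i$, and
$$\mathbb E\sum_{v\text{ split by }U}\frac{\mathrm{cap}_G(S_v)}{a_v}\le\sum_i\frac{\mathbb ED_i}{40\cdot2^iA_i}\le\frac{\mathrm{cap}_G(U)}{20}.$$
By Markov's inequality, $U$ is captured with probability at least $0.95$.

*(Size)*: Levels do not increase along downward paths of $T$, and $F_j$ has depth at most $2L_j$. So a vertex of level $i$ has height $2^{O(i+1)}$. The root contributes $2^{O(I+1)}=O(m)$ to $\Psi$.

Let $v$ have level $i$. For $j<i$ the set $S_v\cap V_j$ is a union of trees of $F_j$, so $\mathrm{cap}_{H_j}(S_v)=\mathrm{cap}_{H_j'}(S_v)$. Therefore
$$R_v=\prod_{j<i}\frac{\mathrm{cap}_{H_j'}(S_v)}{\mathrm{cap}_{H_{j+1}}(S_v)}.$$
Vertices of equal depth in $F_i$ have disjoint sets $S_v$. So at most $2L_i\sum_{j<i}\mathrm{bad}_j(\theta)$ vertices of level $i$ have a factor above $\theta$, where $\mathrm{bad}_j$ refers to the call to Lemma 3.1 that produced $H_{j+1}$.

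Let $\theta_i=C(i+1)^3$, where the integer constant $C\ge256$ is large enough that $(\theta+1)^{6i}\le\exp(\theta/256)$ for all $i$ and all $\theta\ge\theta_i$. Grouping the vertices by their largest factor gives
$$\mathbb E\sum_{v\text{ of level }i}\max\{1,R_v\}^6\le M_i\theta_i^{6i}+2L_i\sum_{\theta=\theta_i}^\infty(\theta+1)^{6i}\sum_{j<i}100\,q_jM_j\exp(-\theta/128).$$
The second term is at most $2^{O(i+1)}m\exp(-(i+1)^3)$. By (2),
$$\mathbb E\Psi\le O(m)+m\sum_{i\ge0}2^{O(i+1)}\Big(\theta_i^{6i}k_i^{-0.52}+k_i^{0.48}\exp(-(i+1)^3)\Big).$$
The series converges, because $\log\theta_i^{6i}=O(i\log(i+2))$ while $\log k_i=\Theta(i^2)$. ∎

## 4 Cut Solvers with Graded Trees

In this section we prove Theorem 1.5 and then our main results. Fix a graded tree of size $\Psi$, and write $c_v:=\mathrm{cap}_G(S_v)$.

A vector $x\in\mathbb R^V$ defines a flow that saturates each edge from its higher endpoint to its lower one, and is zero on ties. For a demand $b$, define the demand left by this flow and the dual objective by
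$$\mathrm{res}^x_v:=b_v-\sum_{e=vv'}u_e\,\mathrm{sign}(x_v-x_{v'}),\qquad\Gamma(x):=\langle x,\mathrm{res}^x\rangle=\langle x,b\rangle-\sum_{e=vv'\in E}u_e|x_v-x_{v'}|.$$
The first sum is over the edges at $v$. We have $\mathrm{res}^x(V)=0$ and $\mathrm{res}^x(U)\ge b(U)-\mathrm{cap}_G(U)$ for every $U$. Also $\Gamma(x+x')\ge\Gamma(x)+\Gamma(x')$. The following two lemmas are proved in Appendix A.

**Lemma 4.1 (Rounding).** *Given $x$ with $\Gamma(x)>0$, we can find $U$ with $b(U)>\mathrm{cap}_G(U)$ in $O(m)$ time.*

**Lemma 4.2 (Sampling).** *After $O(\Psi)$ preprocessing, for any non-root $v$ we can sample an edge $e\in\partial S_v$ with probability $u_e/c_v$ in $O(h_v^2)$ time.*

### 4.1 A Randomized Barrier Method

In this subsection assume $\epsilon\in(0,1]$ and $|b(S_v)|\le c_v$ for all non-root $v$. A *row* is a pair $i=(v,\varsigma)$ with $v$ a non-root and $\varsigma\in\{\pm1\}$. It has a slack $z_i>0$, from which we define
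$$\chi_i=\frac{\varsigma\mathbf 1_{S_v}}{c_v},\qquad\eta_i=\frac{\epsilon}{a_v},\qquad\mu_i=\frac{a_v^2}{z_i},\qquad\phi_i=h_v^4\mu_i^3,\qquad y_i=\frac{3\phi_i}{\eta_iz_i}.$$
The potential is $\Phi=\sum_i\phi_i$. The iterate is $x=\sum_iy_i\chi_i$, which we never store explicitly. The *residual* of row $i$ is $r_i=\langle\chi_i,\mathrm{res}^x\rangle$, so that
$$\sum_iy_ir_i=\Gamma(x).\tag{3}$$

The *class* of row $i$ is the least integer $j\ge0$ with $\mu_i\le2^j$. While $\Phi<2\Psi$, every class is at most $J:=\lceil\frac13\log_2(2\Psi)\rceil$. Set
$$D=2^{J+1}-1,\qquad\xi=1/2000,\qquad\delta=\xi\epsilon^2/D.$$

> **Algorithm 3: Phase$(b,\epsilon)$.** Set all $z_i=1$, so that $\Phi\le\Psi$. While $\Phi<2\Psi$, perform the following step.
> 1. Choose $j\in\{0,\dots,J\}$ with probability $2^j/D$.
> 2. For each row $i=(v,\varsigma)$ of class $j$, sample an edge $v'v''\in\partial S_v$ by Lemma 4.2, with $v'\in S_v$. Set $\hat r_i=\varsigma\,\big(b(S_v)/c_v-\mathrm{sign}(x_{v'}-x_{v''})\big)$.
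> 3. For each of these rows, set $z_i\gets z_i+\xi\epsilon^22^{-j}(1-\hat r_i/\eta_i)$.
>
> The result is $\bar x$, the sum of the iterates used in all the steps.

Let $N\le\infty$ be the number of steps, and call $\delta N$ the *duration* of the phase.

Conditioned on the past and on row $i$ being chosen, $\mathbb E\hat r_i=r_i$ and $|\hat r_i|\le2$. For a row of class $j$, let $p_i=2^j/D$ and $\vartheta_i=\delta/(p_i\eta_iz_i)$. Since $2^j\ge\mu_i$, the update can be written as
$$z_i\gets z_i(1-d_i),\qquad d_i=\vartheta_i(\hat r_i-\eta_i),\qquad\vartheta_i\le\xi\eta_i,\qquad|d_i|\le3\vartheta_i\le3\xi.\tag{4}$$
In particular, the slacks stay positive. We first use this to show that a captured violated cut ends the phase quickly.

**Lemma 4.3 (Duration).** *If the tree captures a set $U$ with $b(U)=\kappa\,\mathrm{cap}_G(U)>0$ and $\kappa>1+\epsilon$, then $\mathbb E[\delta N]\le\epsilon/(\kappa-1-\epsilon)$.*

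*Proof.* Stop the phase after $N'=\min\{N,t\}$ steps for a fixed $t$, and let $\tau=\mathbb E[\delta N']$. In each step the conditional expected change of $z_i$ is $\delta(1-r_i/\eta_i)$. Since $z_i$ starts at $1$ and stays positive,
$$\mathbb E\Big[\delta\sum_{\text{steps}}r_i\Big]\le\eta_i(1+\tau).\tag{5}$$
Up to adding a constant vector, $\mathbf 1_U=\sum_{v\text{ split by }U}c_v\chi_{i(v)}$. Here $i(v)=(v,+1)$ if $v\in U$, and $i(v)=(v,-1)$ otherwise. So in every step
$$(\kappa-1)\,\mathrm{cap}_G(U)\le\mathrm{res}^x(U)=\sum_{v\text{ split by }U}c_v\,r_{i(v)}.$$
Sum over the steps, then apply (5) and the definition of capture. This gives $(\kappa-1)\tau\le\epsilon(1+\tau)$. Rearrange and let $t\to\infty$. ∎

Next we show that a phase rarely ends without producing a violated cut.

**Lemma 4.4 (Soundness).** *The probability that the phase ends with $\Gamma(\bar x)\le0$ is at most $\exp(-10)$.*

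*Proof.* Condition on the past, and let $Y$ be the change of $\Phi$ in the next step. Note that $3p_i\vartheta_i\phi_i=\delta y_i$, and set
$$Q:=\delta\sum_iy_i\eta_i=3\sum_ip_i\vartheta_i\eta_i\phi_i.$$
For $|d|\le3\xi$ we have $(1-d)^{-3}\le1+3d+7d^2$ and $|(1-d)^{-3}-1|\le4|d|$. The first bound, with (3) and (4), gives
$$\mathbb EY\le\sum_i3p_i\vartheta_i\phi_i\,(r_i-\eta_i+21\vartheta_i)\le\delta\,\Gamma(x)-Q/2.$$
The second gives $|Y|\le12\sum_{i\text{ chosen}}\vartheta_i\phi_i\le24\xi\Psi$. By Cauchy–Schwarz,
$$\mathbb EY^2\le144\,\Phi\sum_ip_i\vartheta_i^2\phi_i\le96\,\xi\Psi Q.$$

Let $\lambda=10/\Psi$. Then $|\lambda Y|\le1$ and $\lambda\,\mathbb EY^2\le Q/2$, so
$$\mathbb E\exp(\lambda Y)\le1+\lambda\,\mathbb EY+\lambda^2\,\mathbb EY^2\le\exp(\lambda\delta\,\Gamma(x)).$$
Write $\Phi_t$ and $x^{(t)}$ for the values after $t$ steps. We have shown that
$$\exp\Big(\lambda\Big(\Phi_t-\Phi_0-\delta\sum_{t'<t}\Gamma(x^{(t')})\Big)\Big),$$
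stopped at $N$, is a nonnegative supermartingale starting at $1$.

If the phase ends with $\Gamma(\bar x)\le0$, then $\Phi_N-\Phi_0\ge\Psi$ and $\sum_{t<N}\Gamma(x^{(t)})\le\Gamma(\bar x)\le0$. The supermartingale has then reached $\exp(10)$. By the maximal inequality, this has probability at most $\exp(-10)$. ∎

Finally, we show that the potential controls the cost.

**Lemma 4.5 (Runtime).** *Fix $\epsilon$ and a demand. After $O(\Psi)$ preprocessing, phases for scalar multiples of this demand can be run one after another, each in expected time $O(\Psi\epsilon^{-2}\,\mathbb E[\delta N])$. A finished phase leaves a record from which $\bar x$ can be computed in $O(n)$ time.*

*Proof.* We precompute $c_v$, the demand of each $S_v$, and the structure of Lemma 4.2. We maintain $\Phi$ and a linked list of the rows in each class.

Let $K_j=16\Psi\,8^{-j}$. The sum of $h_v^4$ over the rows of class $j$ is at most $K_j$. For $j=0$ this follows from the definition of $\Psi$. For $j\ge1$ it follows from $\mu_i>2^{j-1}$ and $\Phi<2\Psi$. So sampling and updating class $j$ costs $O(K_j)$, apart from evaluating $x$ at no more than $2K_j$ vertices.

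We have $x_v=x_{p(v)}+(y_{(v,+1)}-y_{(v,-1)})/c_v$, and $x$ is zero at the root. Caching values within the step, the evaluations cost $O(1)$ per distinct ancestor of a queried vertex. At most $\min\{2K_j,\Psi/h^4\}$ of these ancestors have height $h$. Their number is therefore at most
$$\sum_{h\ge1}\frac{\sqrt{2K_j\Psi}}{h^2}=O(\Psi\,8^{-j/2}).$$
As $D=O(\Psi^{1/3})$, the conditional expected cost of a step is
$$O(J)+\sum_j\frac{2^j}{D}\,O(\Psi\,8^{-j/2})=O(\Psi/D)=O(\delta\Psi/\epsilon^2).$$

For each row that has been updated, we store the time of its last update and the sum of its values $y_i$ up to that time. These entries and $N$ form the record. They determine the sum of every $y_i$ over the phase, and one pass down the tree gives $\bar x$. Only updated rows need to be reset for the next phase. ∎

### 4.2 Searching for the Optimal Ratio

A binary search for $\mathrm{OPT}$ would cost a superconstant factor. We instead approach it from above, since Lemma 4.3 makes large guesses cheap.

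Let $U_0$ have the least ratio among the sets $S_v$ and their complements. It exists because $b\ne0$, and it can be found in $O(m)$ time. If $\nu>0$ is at most the ratio of $U_0$, then $\nu b$ satisfies the assumption of Section 4.1.

> **Algorithm 4: Improve$(U,\epsilon)$.** Let $\nu$ be the ratio of $U$, and let $\nu_j=\nu(1+\epsilon)^{-j}$.
> 1. Run Phase$(\nu_jb,\epsilon)$ for $j=0,1,2,\dots$ in turn. Abort once the total time reaches $C\Psi/\epsilon^2$, for a large constant $C$.
> 2. If some phase finished, compute $\bar x$ for the last one. If $\Gamma(\bar x)>0$ for the demand of that phase, round $\bar x$ by Lemma 4.1.
> 3. Return the rounded set if there is one, and $U$ otherwise.

A set rounded from phase $j$ has ratio below $\nu_j$, so the output is never worse than $U$. The runtime is $O(\Psi/\epsilon^2)$.

**Lemma 4.6.** *Suppose the tree captures a set of ratio $\mathrm{OPT}$, and $\nu$ is at most the ratio of $U_0$. Suppose also that $\epsilon=1$ or $\nu\le(1+\epsilon)^6\mathrm{OPT}$. Then with probability at least $0.98$, Improve returns a set of ratio at most $(1+\epsilon)^3\mathrm{OPT}$.*

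*Proof.* We may assume $\nu>(1+\epsilon)^3\mathrm{OPT}$. Let $j^*$ be the last index with $\nu_{j^*}>(1+\epsilon)^2\mathrm{OPT}$. Then $\nu_{j^*}\le(1+\epsilon)^3\mathrm{OPT}$ and $\nu_{j^*+3}\le\mathrm{OPT}$. We regard the phases as independent experiments whose randomness is drawn in advance.

In phase $j^*-l$, Lemma 4.3 applies with $\kappa\ge(1+\epsilon)^{l+2}$, so the expected duration is at most $(1+\epsilon)^{-l-1}$. The sum over $0\le l\le j^*$ is at most $4$, because either $\epsilon=1$ or $j^*\le3$. By Lemma 4.5 and Markov's inequality, for large $C$ the phases $0,\dots,j^*$ all finish in time with probability at least $0.99$.

By Lemma 4.4, with probability at least $1-4\exp(-10)$ none of the phases $j^*,\dots,j^*+3$ ends with $\Gamma(\bar x)\le0$. Assume both events hold.

Phase $j^*+3$ cannot end with $\Gamma(\bar x)>0$, since rounding would give a ratio below $\mathrm{OPT}$. So it never ends. The last finished phase is therefore $j^*$, $j^*+1$ or $j^*+2$, and it yields a set of ratio below $\nu_{j^*}$. ∎

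*Proof of Theorem 1.5.* Let $R=\lceil\log_2(7/\epsilon)\rceil$ and start with $U=U_0$. In stage $k=0,\dots,R$, perform $U\gets\mathrm{Improve}(U,2^{-k})$ a total of $R-k+1$ times.

Say that stage $k$ succeeds if it ends with ratio at most $(1+2^{-k})^3\mathrm{OPT}$. Lemma 4.6 applies to stage $0$. It applies to each later stage if the previous one succeeded, since $(1+2^{1-k})^3\le(1+2^{-k})^6$. So all stages succeed except with probability $\sum_{l\ge1}0.02^l<0.03$.

The final ratio is then at most $(1+7\cdot2^{-R})\mathrm{OPT}\le(1+\epsilon)\mathrm{OPT}$. The time is $O(\Psi\sum_k(R-k+1)4^k)=O(\Psi/\epsilon^2)$. ∎

*Proof of Theorem 1.2.* Fix a set of ratio $\mathrm{OPT}$, and apply Theorem 1.4 followed by Theorem 1.5. This succeeds with probability at least $0.92$ and takes expected time $O(m/\epsilon^2)$. If it exceeds ten times this bound, stop and return any single vertex of positive demand. The success probability is still at least $0.82$. ∎

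*Proof of Theorem 1.1.* If $\epsilon<1/m$, use the exact $O(nm^2)$-time algorithm of [EK72]. Otherwise let $c$ be the least capacity on the $s$–$t$ path of a maximum spanning tree. The minimum cut value $c^*$ satisfies $c\le c^*\le mc$.

Replace each $u_e$ by the nearest point of $[\epsilon c/m,\,5mc]$. The new capacities are polynomially bounded, and the new minimum cut is at most $c^*+\epsilon c\le(1+\epsilon)c^*$. Apply Theorem 1.2 with $b=\mathbf 1_s-\mathbf 1_t$.

When it succeeds, the cut has new capacity at most $(1+\epsilon)^2c^*\le4mc$. It therefore contains no edge whose capacity was lowered, so its original capacity is also at most $(1+\epsilon)^2c^*$. Running the whole procedure with $\epsilon/3$ in place of $\epsilon$ completes the proof. ∎

The hidden constants are very large, and we have not tried to reduce them. Returning a feasible flow requires certifying all cuts at once, which a graded tree does not do. Whether an approximate maximum flow can be found in linear time remains open.

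## References

- [ABN07] I. Abraham, Y. Bartal, O. Neiman. Embedding metrics into ultrametrics and graphs into spanning trees with constant average distortion. SODA 2007.
- [AKPW95] N. Alon, R. Karp, D. Peleg, D. West. A graph-theoretic game and its application to the $k$-server problem. SIAM J. Comput., 1995.
- [BFPRT73] M. Blum, R. Floyd, V. Pratt, R. Rivest, R. Tarjan. Time bounds for selection. JCSS, 1973.
- [BK96] A. Benczúr, D. Karger. Approximating $s$–$t$ minimum cuts in $\tilde O(n^2)$ time. STOC 1996.
- [BSS12] J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. SIAM J. Comput., 2012.
- [CKMST11] P. Christiano, J. Kelner, A. Mądry, D. Spielman, S.-H. Teng. Electrical flows, Laplacian systems, and faster approximation of maximum flow in undirected graphs. STOC 2011.
- [EK72] J. Edmonds, R. Karp. Theoretical improvements in algorithmic efficiency for network flow problems. JACM, 1972.
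- [FHHP11] W. S. Fung, R. Hariharan, N. Harvey, D. Panigrahi. A general framework for graph sparsification. STOC 2011.
- [FLL25] H. Fleischmann, G. Z. Li, J. Li. Faster weak expander decompositions and approximate max flow. arXiv:2511.02943.
- [GH26] I. Gholami, M. Hajiaghayi. Linear minimum cut and near-linear single-source shortest paths. arXiv:2611.34911.
- [GK95] M. Grigoriadis, L. Khachiyan. A sublinear-time randomized approximation algorithm for matrix games. Oper. Res. Lett., 1995.
- [HT84] D. Harel, R. Tarjan. Fast algorithms for finding nearest common ancestors. SIAM J. Comput., 1984.
- [JS20] A. Jambulapati, A. Sidford. Ultrasparse ultrasparsifiers and faster Laplacian system solvers. arXiv 2020; SODA 2021.
- [KKT95] D. Karger, P. Klein, R. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. JACM, 1995.
- [KLOS14] J. Kelner, Y. T. Lee, L. Orecchia, A. Sidford. An almost-linear-time algorithm for approximate max flow in undirected graphs, and its multicommodity generalizations. SODA 2014.
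- [Kou14] I. Koutis. Simple parallel and distributed algorithms for spectral graph sparsification. SPAA 2014.
- [LRW25] J. Li, S. Rao, D. Wang. Congestion-approximators from the bottom up. SODA 2025.
- [LS15] Y. T. Lee, H. Sun. Constructing linear-sized spectral sparsification in almost-linear time. FOCS 2015.
- [Mąd10] A. Mądry. Fast approximation algorithms for cut-based problems in undirected graphs. FOCS 2010.
- [NI92] H. Nagamochi, T. Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. Algorithmica, 1992.
- [Pen16] R. Peng. Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$ time. SODA 2016.
- [Räc08] H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
- [She13] J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
- [She17] J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. STOC 2017.
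- [ST18] A. Sidford, K. Tian. Coordinate methods for accelerating $\ell_\infty$ regression and faster approximate maximum flow. FOCS 2018.
- [Vau26] T. Vaughn. Cut-matching with attenuation: faster expander decompositions and approximate max flow. arXiv:2611.36753.
- [Vos91] M. Vose. A linear algorithm for generating random numbers with a given distribution. IEEE Trans. Softw. Eng., 1991.

## A Rounding and Sampling in Linear Time

Here we prove the two implementation lemmas of Section 4.

*Proof of Lemma 4.1.* Compute $f=\mathrm{res}^x$ once. For a threshold set $U=\{v:x_v>\theta\}$, every edge of $\partial U$ is saturated outward, so $f(U)=b(U)-\mathrm{cap}_G(U)$. It thus suffices to find a threshold set with $f(U)>0$. One exists whenever $f$ sums to zero and $\langle f,x\rangle>0$, because
$$\langle f,x\rangle=\int f(\{v:x_v>\theta\})\,d\theta.$$

To avoid sorting, let $\theta$ be a median coordinate of $x$. Coordinatewise, $x=\max\{x,\theta\}+\min\{x,\theta\}-\theta$. So one of the two truncations has positive inner product with $f$. Replace $x$ by it, and merge all coordinates equal to $\theta$, adding their entries of $f$.

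Nontrivial threshold sets of the new vector are threshold sets of the old one. The number of coordinates falls from $k$ to at most $k/2+1$. Repeat until at most three remain, and then try all thresholds. The total time after computing $f$ is $O(n)$. ∎

*Proof of Lemma 4.2.* List both orientations $(v',v'')$ of every edge in an array, ordered by the preorder number of $v'$ in $T$. The entries with $v'\in S_v$ form an interval $I_v$. Call an entry *$h$-live* if the lowest common ancestor of its endpoints has height greater than $h$. Then $\partial S_v$ corresponds exactly to the $h_v$-live entries of $I_v$.

For each height $h$, divide the array into aligned blocks of length $4^{\lfloor\log_2h\rfloor}=\Theta(h^2)$, and tabulate the total $h$-live capacity of each block. The table for $h=1$ is computed directly. The table for $h>1$ is obtained from the previous one by merging blocks if their length has grown, and subtracting the entries whose common ancestor has height exactly $h$. Each entry is subtracted once. So all the tables cost $O(m+\sum_{h\le n}(m/h^2+1))=O(m)$.

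For each $v$, cut $I_v$ into pieces at the block boundaries for height $h_v$. The live capacity of each piece can be read from the table, except for at most two partial blocks, which we scan. Build a constant-time sampler over the pieces, weighted by live capacity. Intervals of equal height are disjoint, so this costs $O(m+\sum_vh_v^2)=O(\Psi)$ in total.

To answer a query, sample a piece and scan it to choose a live entry with probability proportional to its capacity. This takes $O(h_v^2)$ time. ∎
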